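\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Grafakos--Stefanov condition in the plane]{The sharp $L^p$ range for planar singular integrals under the Grafakos--Stefanov condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a function on the unit circle with integral zero which satisfies the Grafakos--Stefanov condition with exponent $\beta>1$. We prove that the homogeneous singular integral $T_\Omega$ and its maximal truncation are bounded on $L^p(\mathbb{R}^2)$ when $\max\{p,p'\}<p_\beta$, where $p_\beta=2\beta/(2-\beta)$ for $\beta\le 4/3$ and $p_\beta=3\beta$ for $\beta\ge 4/3$. For every $\beta>1$, the number $p_\beta$ is best possible. We also enlarge the known range for the commutators of $T_\Omega$ with ${\rm BMO}$ symbols.
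\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge2$ and let $\Omega\in L^1(S^{d-1})$ have integral zero. With $y'=y/|y|$, put
$$T_\Omega f(x)={\rm p.v.}\int_{\mathbb{R}^d}\frac{\Omega(y')}{|y|^d}f(x-y)dy,\qquad
T^*_\Omega f(x)=\sup_{t>0}\Big|\int_{|y|>t}\frac{\Omega(y')}{|y|^d}f(x-y)dy\Big|.$$
For $b\in{\rm BMO}(\mathbb{R}^d)$, write $T_{\Omega,b}f=bT_\Omega f-T_\Omega(bf)$. When $\Omega\in L\log L(S^{d-1})$, the operator $T_\Omega$ is bounded on $L^p$ for $1<p<\infty$, by Calder\'on and Zygmund \cite{cz}, and is of weak type $(1,1)$, by Seeger \cite{se}. Hu and Tao \cite{ht} developed Seeger's microlocal method into an $L\log L$ endpoint estimate for $T_{\Omega,b}$ with $\Omega\in L(\log L)^2(S^{d-1})$. Lin and Xue \cite{lx} have recently extended that estimate to maximal truncations.

These hypotheses limit the size of $\Omega$. The formula for the multiplier of $T_\Omega$ suggests limiting instead the mass of $\Omega$ near great circles. This led Grafakos and Stefanov \cite{gs} to the condition
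\begin{equation}\label{eq1.1}
[\Omega]_\beta:=\sup_{\xi\in S^{d-1}}\int_{S^{d-1}}|\Omega(\theta)|\log^\beta\Big(\frac{\rm e}{|\theta\cdot\xi|}\Big)d\theta<\infty .
\end{equation}
Write $p^*=\max\{p,p'\}$. It was shown in \cite{gs} that \eqref{eq1.1} with $\beta>1$ makes $T_\Omega$ bounded on $L^p$ for $p^*<\beta+1$. Fan, Guo and Pan \cite{fgp} obtained the following range, which to our knowledge has remained the best one for $T_\Omega$.

\begin{theorem}\label{thm1.1}
Suppose that $\beta>1$ and $[\Omega]_\beta<\infty$. Then $T_\Omega$ is bounded on $L^p(\mathbb{R}^d)$ for $p^*<2\beta$. If $\beta>3/2$, then $T^*_\Omega$ is bounded on $L^p(\mathbb{R}^d)$ for $p^*<2\beta-1$.
\end{theorem}

For the commutator, Hu, Sun and Wang \cite{hsw} gave the first results under \eqref{eq1.1}, and Chen and Ding \cite{cd} proved boundedness for $\beta>2$ and $p^*<\beta$.

The question of the exact range in Theorem \ref{thm1.1} goes back to \cite{gs}. Some restriction on $p$ is needed. For $1\le\beta<2$, Grafakos, Honz\'ik and Ryabogin \cite{ghr} found kernels satisfying \eqref{eq1.1} for which $T_\Omega$ is unbounded when $p^*>2\beta/(2-\beta)$. Working with a related condition on the integrals of $\Omega$ over arcs of $S^1$, Honz\'ik \cite{hon} showed that boundedness can fail when $p^*>3\beta$. Thus there was a gap between the positive and the negative results for every $\beta>1$.

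We close this gap in the plane. Set
$$p_\beta=\begin{cases}2\beta/(2-\beta),&1<\beta\le4/3,\\ 3\beta,&\beta\ge4/3,\end{cases}
\qquad \gamma(p)=\min\Big\{\frac3{p^*},\ \frac12+\frac1{p^*}\Big\}.$$
Then $p_\beta>2\beta$, and $p^*<p_\beta$ is equivalent to $\beta\gamma(p)>1$. Our main result is the following.

\begin{theorem}\label{thm1.2}
Let $\beta>1$, and let $\Omega\in L^1(S^1)$ have integral zero and satisfy \eqref{eq1.1}. If $p^*<p_\beta$, then
$$\|T_\Omega f\|_{L^p(\mathbb{R}^2)}+\|T^*_\Omega f\|_{L^p(\mathbb{R}^2)}\lesssim_{p,\beta}[\Omega]_\beta\|f\|_{L^p(\mathbb{R}^2)}.$$
\end{theorem}

The exponent $p_\beta$ cannot be increased. The two obstructions are those of \cite{ghr,hon}; we give a short proof of both under condition \eqref{eq1.1}.

\begin{theorem}\label{thm1.3}
Let $\beta>1$ and $p_\beta<p^*<\infty$. There is an even function $\Omega\in L^1(S^1)$, with integral zero and $[\Omega]_\beta<\infty$, such that $T_\Omega$ is unbounded on $L^p(\mathbb{R}^2)$.
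\end{theorem}

Our proof also improves the planar case of \cite{cd} for all $\beta>2$.

\begin{theorem}\label{thm1.4}
Let $\beta>2$ and let $\Omega$ be as in Theorem \ref{thm1.2}. If $p^*<p_{\beta/2}$ and $b\in{\rm BMO}(\mathbb{R}^2)$, then for bounded $f$ with compact support,
$$\|T_{\Omega,b}f\|_{L^p(\mathbb{R}^2)}\lesssim_{p,\beta}[\Omega]_\beta\|b\|_{{\rm BMO}(\mathbb{R}^2)}\|f\|_{L^p(\mathbb{R}^2)}.$$
\end{theorem}

\begin{remark}
We start from the scheme of \cite{se,dl,ht}. The kernel is cut into sectors, and each sector is paired with a Fourier projection onto the nearly orthogonal frequencies. The complementary frequencies give a negligible error, and the main term is governed by the overlap of strips. Here the sectors have equal $|\Omega|$-mass instead of equal width. At angular resolution $2^{-N}$ this leaves about $N^\beta$ directions, separated by a number $\delta$ with $\log(1/\delta)$ almost as large as $N$. Hence even a loss of $\log(1/\delta)$ would change the range of $p$.

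The new ingredient is Lemma \ref{lem2.1}, an estimate of Szemer\'edi--Trotter type \cite{st} for unions of strips. It allows strips of arbitrary widths, and its constant does not depend on $\delta$. The separation of high and low frequencies in its proof is an idea of Guth, Solomon and Wang \cite{gsw}, who treated well spaced tubes. Theorem \ref{thm1.4} is obtained as in \cite[Section 5]{ht}, by combining interpolation with change of measure \cite{sw} and the conjugation method of \cite{crw}.
\end{remark}

\begin{remark}
We do not decide the borderline case $p^*=p_\beta$ or the case $d\ge3$, and we do not claim that Theorem \ref{thm1.4} is sharp.
\end{remark}

Section 2 contains the estimate for strips. In Section 3 we deduce Theorems \ref{thm1.2} and \ref{thm1.4} from two $L^4$ inequalities, \eqref{key1} and \eqref{key2}, which are established in Sections 4 and 5. Theorem \ref{thm1.3} is proved in Section 6.

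From now on $d=2$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on $\beta$, on the Lebesgue exponents and on a small number $\varepsilon>0$. We write $\|\cdot\|_p$ for the $L^p$ norm of a function or of an operator, $\langle u\rangle_E$ for the average of $u$ over $E$, and $\mathcal{M}$ for the uncentered Hardy--Littlewood maximal operator. The Fourier transform is $\widehat f(\xi)=\int f(x){\rm e}^{-ix\cdot\xi}dx$, and the spectrum of $f$ is the support of $\widehat f$. Standard facts quoted without reference can be found in \cite{gra}.

\section{Preliminary results on strips}

We call unit vectors $\theta_k$ \emph{$\delta$-separated} if they lie in an arc of length at most $1$ and the angle between any two of them is at least $\delta$. Put $\pi_kx=x\cdot\theta_k^\perp$. For $A\subset\mathbb{R}$, the set $\pi_k^{-1}A$ is a union of lines parallel to $\theta_k$. Fix a Schwartz function $\Phi\ge0$ on $\mathbb{R}^2$, with spectrum in the unit disc, such that $\Phi(x)\ge1$ for $|x|\le2$.

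\begin{lemma}\label{lem2.1}
There is an absolute constant $\kappa\in(0,1/2)$ with the following property. Let $0<\delta\le1/8$, $0<\tau<1$ and $r\ge20$. Let $\{\theta_k\}$ be $\delta$-separated, let $A_k\subset\mathbb{R}$ be compact sets, and let $B$ be a disc of radius $\rho$. Denote by $E$ the set of $x\in B$ such that $\pi_kx\in A_k$ for at least $r$ indices $k$, and
\begin{equation}\label{eq2.1}
\sum_k\big|A_k\cap[\pi_kx-\ell,\pi_kx+\ell]\big|\le\kappa\tau r\ell\qquad\text{for all }\ell\ge\delta^3\rho .
\end{equation}
Then, with an absolute constant,
$$|E|\lesssim\tau r^{-2}\rho\sum_k|A_k|.$$
\end{lemma}

\begin{proof}
Put $\ell_0=\delta^3\rho$ and $\ell_1=\delta\rho/4$. Partition $\mathbb{R}$ into intervals of length $\ell_0$ and bisect them repeatedly. Among all the intervals so obtained, take the maximal ones with $|A_k\cap I|>\tau|I|$. Since $\tau<1$, they cover almost all of $A_k$. Let $\mathcal{I}_k$ consist of those which are shorter than $\ell_0$. Then
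\begin{equation}\label{eq2.2}
\tau|I|<|A_k\cap I|\le2\tau|I|,\qquad I\in\mathcal{I}_k.
\end{equation}
Let $U_k$ be the union of the closed concentric dilates $5I$, $I\in\mathcal{I}_k$. By \eqref{eq2.2}, we have $|U_k|\le5\tau^{-1}|A_k|$, and for $t\in\mathbb{R}$ and $\ell\ge\ell_0$,
\begin{equation}\label{eq2.3}
|U_k\cap[t-\ell,t+\ell]|\le5\tau^{-1}|A_k\cap[t-4\ell,t+4\ell]|.
\end{equation}

Take a Schwartz function $\varphi$ on $\mathbb{R}$ with $\widehat\varphi=1$ on $[-1,1]$. Define
$$v_k=\chi_{U_k},\qquad v_k^{\rm lo}=v_k*\big(\ell_1^{-1}\varphi(\cdot/\ell_1)\big),\qquad v_k^{\rm hi}=v_k-v_k^{\rm lo}.$$
Let $v=\sum_kv_k\circ\pi_k$, and define $v^{\rm lo}$ and $v^{\rm hi}$ in the same way. If $x\in E$ and $|y-x|\le\ell_1$, then \eqref{eq2.3} and \eqref{eq2.1} give
$$|v^{\rm lo}(y)|\lesssim\sum_{m\ge1}2^{-2m}\ell_1^{-1}\sum_k\big|U_k\cap[\pi_kx-2^m\ell_1,\pi_kx+2^m\ell_1]\big|\lesssim\kappa r.$$
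We fix $\kappa$ so small that $|v^{\rm lo}(y)|\le r/40$ for all such $y$.

For $k\ne l$, the spectrum of $(v_k^{\rm hi}\circ\pi_k)\overline{(v_l^{\rm hi}\circ\pi_l)}$ consists of points $t\theta_k^\perp+t'\theta_l^\perp$ with $|t|\ge1/\ell_1$. These points have modulus at least $\ell_1^{-1}\sin\delta\ge2/\rho$. Hence the functions $v_k^{\rm hi}\circ\pi_k$ are orthogonal with respect to the weight $\Phi((y-x_B)/\rho)$, where $x_B$ is the center of $B$. It follows that
\begin{equation}\label{eq2.4}
\int_{2B}|v^{\rm hi}|^2\lesssim\rho\sum_k\|v_k^{\rm hi}\|^2_{L^2(\mathbb{R})}\lesssim\tau^{-1}\rho\sum_k|A_k|.
\end{equation}
Set
$$Z=\{y\in2B:\ v(y)\ge r/20,\ |v^{\rm lo}(y)|\le r/40\},$$
and note that $v\le2|v^{\rm hi}|$ on $Z$.

Let $x\in E$. Denote by $\mathcal{K}$ the set of $k$ such that $\pi_kx\in A_k\cap I_k$ for some $I_k\in\mathcal{I}_k$. By \eqref{eq2.1} with $\ell=\ell_0$, at most $\kappa r$ of the points $\pi_kx$ lie in a selected interval of length $\ell_0$. So $n:={\rm card}\,\mathcal{K}\ge r/2\ge10$ for almost every $x\in E$. For distinct $k,l\in\mathcal{K}$, the parallelogram
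$$P_{kl}=\pi_k^{-1}I_k\cap\pi_l^{-1}I_l$$
contains $x$ and has diameter at most $\ell_0/\sin\delta\le\ell_1$. We claim that $P_{kl}\subset Z$ for at least $r^2/80$ pairs $\{k,l\}$.

Consider the linear forms $L_k=\pi_k/|I_k|$. Given three elements of $\mathcal{K}$, name them $k,l,j$ so that $|\det(L_k,L_l)|$ is the largest of the three determinants. By Cramer's rule, $L_j=aL_k+a'L_l$ with $|a|,|a'|\le1$. Thus $|L_j(y-x)|\le2$ for $y\in P_{kl}$, and so
\begin{equation}\label{eq2.5}
\pi_j(P_{kl})\subset U_j .
\end{equation}
Hence \eqref{eq2.5} holds for at least $\binom n3\ge n^3/10$ choices of $(\{k,l\},j)$ in $\mathcal{K}$. The pairs $\{k,l\}$ admitting fewer than $n/10$ values of $j$ account for at most $n^3/20$ of these choices. Therefore at least $n^2/20\ge r^2/80$ pairs admit $n/10$ or more values. For such a pair, $v\ge r/20$ on $P_{kl}$, and the claim follows.

Finally, for $I\in\mathcal{I}_k$ and $J\in\mathcal{I}_l$ put $P_{I,J}=\pi_k^{-1}I\cap\pi_l^{-1}J$. For fixed $k\ne l$ these parallelograms are disjoint. By \eqref{eq2.2}, the set $\pi_k^{-1}A_k\cap\pi_l^{-1}A_l$ occupies a proportion at most $4\tau^2$ of each of them. Integrating the claim over $E$, we find that
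$$\frac{r^2}{80}|E|\le4\tau^2\sum_{k<l}\ \sum_{\substack{I\in\mathcal{I}_k,\,J\in\mathcal{I}_l\\ P_{I,J}\subset Z}}|P_{I,J}|
\le4\tau^2\int_Zv^2\le16\tau^2\int_{2B}|v^{\rm hi}|^2 .$$
The lemma now follows from \eqref{eq2.4}.
\end{proof}

\section{Proofs of Theorem \ref{thm1.2} and Theorem \ref{thm1.4}}

We normalize $[\Omega]_\beta=1$, so that $\|\Omega\|_{L^1(S^1)}\le1$. Take a smooth $\phi\ge0$, supported in $[1/2,2]$, with $\sum_j\phi(2^{-j}t)=1$ for $t>0$. Put $\psi(t)=\phi(t)/t$ and
$$K_j(x)=\frac{\Omega(x')}{|x|^2}\phi(2^{-j}|x|),\qquad \mathcal{A}_{\theta,j}f(x)=\int_{\mathbb{R}}f(x-2^jt\theta)\psi(t)dt .$$
Then $K_j*f=\int_{S^1}\Omega(\theta)\mathcal{A}_{\theta,j}f\,d\theta$.

We group the frequencies in blocks, as in \cite{drf,hrt}. Let $\eta$ be smooth and radial, with $0\le\eta\le1$, $\eta(\xi)=1$ for $|\xi|\le1$ and $\eta(\xi)=0$ for $|\xi|\ge2$. Let $V_m$ have the symbol $\eta(2^m\xi)$. For $N\in\{1,2,4,\dots\}$, put
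$$W_j=V_{j-2N}-V_{j-N},\qquad\widetilde W_j=V_{j-2N-1}-V_{j-N+1}.$$
The symbol of $W_j$ is supported in
$$\Delta_j=\{\xi:\ 2^{N-j}\le|\xi|\le2^{2N+1-j}\},$$
where the symbol of $\widetilde W_j$ equals $1$. For $0\le\nu<4N$, define
$$D_\theta=\sum_{j\equiv\nu}\mathcal{A}_{\theta,j}W_j,\qquad T_{N,\nu}f=\sum_{j\equiv\nu}K_j*W_jf=\int_{S^1}\Omega(\theta)D_\theta f\,d\theta ,$$
where congruences are modulo $4N$. With $T^0f=\sum_jK_j*V_{j-1}f$, we have
\begin{equation}\label{eq3.1}
T_\Omega=T^0+\sum_N\sum_{\nu}T_{N,\nu}.
\end{equation}
Since $\Omega$ has integral zero, $T^0$ is a standard Calder\'on--Zygmund operator. The derivatives of order $m$ of the symbol of $T_{N,\nu}$ are $O_m(2^{2Nm}|\xi|^{-m})$. So $T_{N,\nu}$ is a Calder\'on--Zygmund operator with constants $O(2^{CN})$.

The sums $\sum_{j\equiv\nu}\pm W_j$ and $\sum_{j\equiv\nu}\pm\widetilde W_j$ are Mikhlin multipliers, uniformly in $N$, $\nu$ and the signs. Let $1<q<\infty$, and let $u_j$ have spectrum in $\Delta_j$. By Khintchine's inequality,
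\begin{equation}\label{eq3.2}
\Big\|\sum_{j\equiv\nu}u_j\Big\|_q\approx\Big\|\Big(\sum_{j\equiv\nu}|u_j|^2\Big)^{\frac12}\Big\|_q,\qquad
\Big\|\Big(\sum_{j\equiv\nu}\big(|W_jf|^2+|\widetilde W_jf|^2\big)\Big)^{\frac12}\Big\|_q\lesssim\|f\|_q .
\end{equation}
Together with the Fefferman--Stein maximal inequality on the lines parallel to $\theta$, this yields
\begin{equation}\label{eq3.3}
\|D_\theta\|_q\lesssim1,\qquad1<q<\infty .
\end{equation}

Now let $N$ be large, depending on $\beta$, and put
$$\delta=2^{-N/(\log N)^2},\qquad M=\lceil N^\beta\rceil .$$
Fix $\delta$-separated directions $\theta_k$, at most $M$ in number, and complex numbers $c_k$ with $|c_k|\le1$. Let $G_k$ be the Fourier projection onto the double cone
$$\Gamma_k=\{\xi:\ |\theta_k\cdot\xi|\le\delta|\xi|/10\}.$$
Each $G_k$ is a sum of two products of projections onto half-planes. Hence $\|G_k\|_q\lesssim1$ for $1<q<\infty$. The cones are separated:
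\begin{equation}\label{eq3.4}
|\xi-\zeta|\ge\delta|\xi|/2\qquad\text{if }\xi\in\Gamma_k,\ \zeta\in\Gamma_l,\ k\ne l .
\end{equation}
The symbol of $\mathcal{A}_{\theta_k,j}$ is $\widehat\psi(2^j\theta_k\cdot\xi)$, which is $O((\delta2^N)^{-1})=O(2^{-N/2})$ on $\Delta_j\setminus\Gamma_k$. Consequently,
\begin{equation}\label{eq3.5}
\|(I-G_k)\mathcal{A}_{\theta_k,j}W_j\|_2+\|(I-G_k)D_{\theta_k}\|_2\lesssim2^{-N/2},
\end{equation}
and, because $M2^{-N/2}\lesssim1$,
\begin{equation}\label{eq3.6}
\sum_k|\widehat\psi(2^j\theta_k\cdot\xi)|\lesssim1,\qquad\xi\in\Delta_j .
\end{equation}
The last bound also holds with $\psi'$ in place of $\psi$.

The two key estimates state that for every $\varepsilon>0$,
\begin{equation}\label{key1}
\Big\|\sum_kc_k\mathcal{A}_{\theta_k,0}W_0f\Big\|_4\lesssim M^{1/4+\varepsilon}\|f\|_4
\end{equation}
and
\begin{equation}\label{key2}
\Big\|\sum_kc_kD_{\theta_k}f\Big\|_4\lesssim M^{1/4+\varepsilon}\|f\|_4 .
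\end{equation}
The first is proved in Section 4, and it is used in Section 5 to prove the second. We assume them for the rest of this section.

\begin{lemma}\label{lem3.1}
For $1<p<\infty$ and $\varepsilon>0$, we have $\|T_{N,\nu}\|_p\lesssim N^{-\beta\gamma(p)+\varepsilon}$.
\end{lemma}

\begin{proof}
By \eqref{eq3.3}, we may take $N$ large. The operator $\sum_kc_kD_{\theta_k}$ has norm $O(1)$ on $L^2$ by \eqref{eq3.6}. It has norm $O(M)$ on every $L^q$, $1<q<\infty$, by \eqref{eq3.3}. Interpolate these bounds with \eqref{key2}, taking $q$ large, and use duality for $p<2$. This gives
\begin{equation}\label{eq3.9}
\Big\|\sum_kc_kD_{\theta_k}\Big\|_p\lesssim M^{1-\gamma(p)+\varepsilon}.
\end{equation}

Apply \eqref{eq1.1} with $\xi$ orthogonal to the midpoint of an arc of length at most $\delta$. It shows that the integral of $|\Omega|$ over this arc is less than
$$\mu:=\big(2(\log N)^2/N\big)^\beta .$$
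Split $S^1$ into seven arcs of length less than $1$. Cut each of them into consecutive arcs $J_1,\dots,J_n$ such that $\int_{J_k}|\Omega|=\mu$ for $k<n$ and $\int_{J_n}|\Omega|\le\mu$. Then $n\le1+1/\mu\le M$, and $J_k$ is longer than $\delta$ for $k<n$.

Choose $\theta_k\in J_k$ at random, with density proportional to $|\Omega|$; an arc on which $\Omega$ vanishes is omitted. Put $c_k=\mu^{-1}\|\Omega\|_{L^1(J_k)}\Omega(\theta_k)/|\Omega(\theta_k)|$. Then $|c_k|\le1$ and
$$\int_{J_k}\Omega(\theta)D_\theta f\,d\theta=\mu\,\mathbb{E}\big(c_kD_{\theta_k}f\big).$$
The directions with $k$ even are $\delta$-separated, and so are those with $k$ odd. By \eqref{eq3.9} and Minkowski's inequality, $\|T_{N,\nu}\|_p\lesssim\mu M^{1-\gamma(p)+\varepsilon}$. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

{\it Proof of Theorem \ref{thm1.2}}. It suffices to estimate $T^*_\Omega f$ for Schwartz functions $f$. We have
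$$T^*_\Omega f\le\sup_{J\in\mathbb{Z}}\Big|\sum_{j\ge J}K_j*f\Big|+C\sup_{j\in\mathbb{Z}}|K_j|*|f|.$$
The last operator is bounded on $L^p$ by the method of rotations. Decompose the sum over $j\ge J$ as in \eqref{eq3.1}. The maximal partial sums of $T^0$ are bounded on $L^p$ by Calder\'on--Zygmund theory. For the other terms, let $J'$ be the least integer with $J'\ge J$ and $J'\equiv\nu$. The location of the sets $\Delta_j$ shows that
$$\Big|\sum_{j\ge J,\ j\equiv\nu}K_j*W_jf\Big|=|V_{J'-2N-1}T_{N,\nu}f|\lesssim\mathcal{M}(T_{N,\nu}f).$$
There are $4N$ values of $\nu$. Hence Lemma \ref{lem3.1} gives
$$\|T^*_\Omega f\|_p\lesssim\Big(1+\sum_NN^{1-\beta\gamma(p)+\varepsilon}\Big)\|f\|_p .$$
The series runs over powers of $2$, and it converges for small $\varepsilon$ because $\beta\gamma(p)>1$.\qed

\medskip

{\it Proof of Theorem \ref{thm1.4}}. We may assume that $b$ is real and $\|b\|_{\rm BMO}=1$. By the John--Nirenberg inequality, there is $t_0>0$ such that the weights ${\rm e}^{ptb}$, $|t|\le t_0$, have uniformly bounded $A_p$ constants. For these $t$, the norm of $T_{N,\nu}$ on $L^p({\rm e}^{ptb})$ is $O(2^{CN})$. Interpolate this bound with Lemma \ref{lem3.1} by the Stein--Weiss theorem \cite{sw}, with parameter $1/N$. We obtain
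$$\|T_{N,\nu}\|_{L^p({\rm e}^{ptb})\to L^p({\rm e}^{ptb})}\lesssim N^{-\beta\gamma(p)+\varepsilon},\qquad|t|\le t_0/N .$$
The formula
$$[b,T_{N,\nu}]f=\frac1{2\pi i}\int_{|z|=t_0/N}{\rm e}^{zb}T_{N,\nu}({\rm e}^{-zb}f)\frac{dz}{z^2}$$
then gives $\|[b,T_{N,\nu}]\|_p\lesssim N^{1-\beta\gamma(p)+\varepsilon}$. These bounds are summable in $N$ and $\nu$, since $p^*<p_{\beta/2}$ means that $\beta\gamma(p)>2$. Also $[b,T^0]$ is bounded on $L^p$ by \cite{crw}. Finally, $f$ and $bf$ belong to $L^2$, and \eqref{eq3.1} converges in the operator norm of $L^2$. So the sum of these commutators is $T_{\Omega,b}f$.\qed

\section{Proof of inequality \eqref{key1}}

In this section, $A\lessapprox B$ stands for $A\lesssim(\log N)^CB$. Let $X$ be a set of finite measure and let $|f|\le\chi_X$. Put
$$g_k=c_k\mathcal{A}_{\theta_k,0}W_0f,\qquad g_k'=\theta_k\cdot\nabla g_k,\qquad F=\sum_kg_k,\qquad\mathcal{S}=\sum_k|g_k|^2 .$$
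The function $g_k'$ has the same form as $g_k$, with $\psi'$ in place of $\psi$. The kernel of $W_0$ has bounded $L^1$ norm, so
\begin{equation}\label{eq4.1}
|g_k|+|g_k'|\lesssim1 .
\end{equation}
Write $w_k=|g_k|^2+|g_k'|^2$. By \eqref{eq3.6} and Plancherel's theorem,
\begin{equation}\label{eq4.2}
\|F\|_2^2+\sum_k\|w_k\|_1\lesssim\|f\|_2^2\le|X| .
\end{equation}

We first need a square function estimate in the tradition of C\'ordoba \cite{cor}; see \cite{adhpr} for general results with arbitrary directions. The version required here has a short proof.

\begin{lemma}\label{lem4.1}
We have $\|\mathcal{S}\|_2^2\lesssim|X|\log N$.
\end{lemma}

\begin{proof}
Let $\delta/2\le\alpha\le1$, and let $R$ be a $4\times4\alpha$ rectangle whose side of length $4$ is parallel to a unit vector $\theta_*$. Denote by $\alpha_k$ the angle between $\theta_k$ and $\theta_*$. We claim that
\begin{equation}\label{eq4.3}
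\sum_{k:\,\alpha_k\le\alpha}\langle w_k\rangle_R\lesssim1 .
\end{equation}
Indeed, for these $k$ the values of $g_k$ and $g_k'$ on $R$ depend only on the values of $W_0f$ on $2R$. On $2R$, the decay of the kernel of $W_0$ gives
$$|W_0(f\chi_{\mathbb{R}^2\setminus3R})|\lesssim(\delta2^N)^{-1}\le2^{-N/2}.$$
Applying the first inequality of \eqref{eq4.2} to $f\chi_{3R}$, we bound the sum in \eqref{eq4.3} by $C(1+M2^{-N})$. This proves the claim.

The one-dimensional Sobolev inequality gives $|g_k(x)|^2\lesssim\int_{-1}^1w_k(x+t\theta_k)dt$. Hence, for $k\ne l$,
\begin{equation}\label{eq4.4}
\int|g_k|^2|g_l|^2\lesssim\int w_l(y)\langle w_k\rangle_{y+Q_{kl}}dy,\qquad Q_{kl}=\{t\theta_k+t'\theta_l:\ |t|,|t'|\le1\}.
\end{equation}
Order the directions along their arc, and split the index set repeatedly into two consecutive halves until singletons remain. Each pair $k\ne l$ is separated at exactly one splitting, and each index takes part in $O(\log N)$ splittings.

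Fix one splitting, and let $\theta_*$ be the midpoint of the gap between its two halves. If $k$ and $l$ lie in opposite halves, then $\alpha_k,\alpha_l\ge\delta/2$, and the angle between $\theta_k$ and $\theta_l$ is $\alpha_k+\alpha_l$. By symmetry we may sum only over the pairs with $\alpha_k\le\alpha_l$. For these, $Q_{kl}$ is contained in the $4\times4\alpha_l$ rectangle along $\theta_*$ centered at the origin, and the two sets have comparable areas. By \eqref{eq4.3}, the sum of \eqref{eq4.4} over $k$ is $O(\|w_l\|_1)$.

We now sum over $l$ and over the splittings, using \eqref{eq4.2}. The terms with $k=l$ contribute $O(|X|)$ by \eqref{eq4.1} and \eqref{eq4.2}. This proves the lemma.
\end{proof}

{\it Proof of inequality \eqref{key1}}. We will show that
\begin{equation}\label{eq4.5}
|\{x:\ |F(x)|>\lambda\}|\lessapprox M\lambda^{-4}|X|,\qquad\lambda>0 .
\end{equation}
This is enough. The operator in \eqref{key1} has norm $O(1)$ on $L^2$ and $O(M)$ on $L^\infty$. So \eqref{eq4.5} and the Marcinkiewicz theorem give the bound $O(M^{1/4+\varepsilon})$ for two exponents close to $4$, one on each side. The Riesz--Thorin theorem then gives \eqref{key1}.

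Put
$$\sigma_0=\frac{c\lambda^2}{M\log N},$$
where $c\in(0,1)$ is a small constant chosen below. If $\sigma_0\le2$, then \eqref{eq4.5} follows from \eqref{eq4.2} and Chebyshev's inequality. Thus we assume $\sigma_0>2$, and in particular $\lambda\ge M^{1/2}$. By \eqref{eq4.1}, we may also assume $\lambda\lesssim M$.

For $i\ge1$, define
$$\rho_i=\delta^{3i},\qquad\mathcal{S}_i(x)=1+\sup_{\ell\ge\rho_i}\langle\mathcal{S}\rangle_{B(x,\ell)} .$$
Then $1\le\mathcal{S}_1\le\mathcal{S}_2\le\dots\le CM$. Take the least integer $m$ with $2^m>CM$. For every $x$ there is an $i\le m$ such that
\begin{equation}\label{eq4.6}
\mathcal{S}_{i+1}(x)\le2\mathcal{S}_i(x).
\end{equation}
Since $m\lesssim\log N$, we have $\rho_{m+1}\ge2^{-N/4}$ for large $N$. Let $Y=\{\mathcal{S}_{m+1}>\sigma_0\}$. We estimate the level set of $F$ on $Y$ by orthogonality, and off $Y$ by Lemma \ref{lem2.1}.

\smallskip
{\it The part in $Y$}. Let $Y'$ be the open $\rho_{m+1}$-neighborhood of $Y$. Then $\mathcal{M}\mathcal{S}>\sigma_0/2$ on $Y'$, and so $|Y'|\lesssim\sigma_0^{-2}\|\mathcal{S}\|_2^2$. The weight
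$$w=\chi_{Y'}*\big(\rho_{m+1}^{-2}\Phi(\cdot/\rho_{m+1})\big)$$
satisfies $0\le w\lesssim1$, $w\ge1$ on $Y$, and $\|w\|_2\lesssim\sigma_0^{-1}\|\mathcal{S}\|_2$. Its spectrum lies in $\{|\xi|\le2^{N/4}\}$. By \eqref{eq3.4}, the functions $G_kg_k$ are orthogonal in $L^2(w)$. By \eqref{eq3.5}, $\|g_k-G_kg_k\|_2^2\lesssim2^{-N}|X|$. Therefore
$$\lambda^2|Y\cap\{|F|>\lambda\}|\le\int|F|^2w\lesssim\int\mathcal{S}w+M^22^{-N}|X|\lesssim\sigma_0^{-1}\|\mathcal{S}\|_2^2+M^22^{-N}|X| .$$
By Lemma \ref{lem4.1} and $\lambda\lesssim M$, the right side is $\lessapprox M\lambda^{-2}|X|$, as required.

\smallskip
{\it The part outside $Y$}. By \eqref{eq4.1}, only powers of two $a$ with $\lambda/(4M)\le a\lesssim1$ will occur. Let $\Lambda\approx\log N$ be an upper bound for their number. Suppose that $|F(x)|>\lambda$. The terms with $|g_k(x)|<\lambda/(2M)$ contribute at most $\lambda/2$. So, for one of these numbers $a$,
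\begin{equation}\label{eq4.7}
{\rm card}\{k:\ |g_k(x)|\ge a\}\ge r:=\frac{\lambda}{4a\Lambda}.
\end{equation}
Let $E_{a,i}$ be the set of $x\notin Y$ which satisfy \eqref{eq4.6} and \eqref{eq4.7}. There are $O((\log N)^2)$ such sets, so it suffices to estimate one of them. If it is nonempty, then $r\le M$. Also $r\gtrsim M^{1/2}/\log N$, and hence $r\ge20$. Thus
\begin{equation}\label{eq4.8}
a^2r\gtrsim\frac{\lambda^2}{M\log N},\qquad a^{-4}r^{-3}=\frac r{(ar)^4}\lessapprox M\lambda^{-4}.
\end{equation}

Cover the plane by closed discs $B$ of radius $\rho=\rho_i$ such that the discs $5B$ have bounded overlap. Fix a disc $B$ which meets $E_{a,i}$. The function $\mathcal{S}_i$ is comparable on $5B$ to a constant $\sigma_B$. Since $B\not\subset Y$, we have $\sigma_B\lesssim\sigma_0$. Define the compact sets
$$A_k=\{\pi_kx:\ x\in B,\ |g_k(x)|\ge a\}.$$
We have $|g_k'|\lesssim1$ and $\rho\le\delta^3$, while $a\ge M^{-1/2}/4$. It follows that $|g_k|\ge a/2$ on $5B\cap\pi_k^{-1}A_k$ for large $N$.

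Let $x\in B$ and $\ell\le2\rho$. Integrate $|g_k|^2$ over the square of side $2\ell$ centered at $x$ with a side parallel to $\theta_k$, and sum in $k$. This gives
\begin{equation}\label{eq4.9}
\sum_k\big|A_k\cap[\pi_kx-\ell,\pi_kx+\ell]\big|\lesssim a^{-2}\ell^{-1}\int_{B(x,2\ell)}\mathcal{S}.
\end{equation}
When $\ell=2\rho$, the interval contains $A_k$. So
$$\rho\sum_k|A_k|\lesssim a^{-2}\int_{5B}\mathcal{S}.$$

Now let $x\in E_{a,i}\cap B$. By \eqref{eq4.6}, the left side of \eqref{eq4.9} is $O(a^{-2}\sigma_B\ell)$ for $\rho_{i+1}\le\ell\le2\rho$. The same bound holds for $\ell>2\rho$, because the left side no longer changes. Since $\rho_{i+1}=\delta^3\rho$, condition \eqref{eq2.1} holds with
$$\tau=\frac{C_1\sigma_B}{a^2r}$$
for a suitable constant $C_1$. By \eqref{eq4.8}, we have $\tau\lesssim c$, and we fix $c$ so that $\tau<1$. Lemma \ref{lem2.1} and \eqref{eq4.8} now yield
$$|E_{a,i}\cap B|\lesssim a^{-4}r^{-3}\sigma_B\int_{5B}\mathcal{S}\lessapprox M\lambda^{-4}\int_{5B}\mathcal{S}_i\,\mathcal{S}.$$
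Sum over $B$ and use $\mathcal{S}_i\le1+\mathcal{M}\mathcal{S}$. By \eqref{eq4.2} and Lemma \ref{lem4.1},
$$|E_{a,i}|\lessapprox M\lambda^{-4}\big(\|\mathcal{S}\|_1+\|\mathcal{S}\|_2^2\big)\lessapprox M\lambda^{-4}|X| .$$
This establishes \eqref{eq4.5}, and with it \eqref{key1}.\qed

\section{Proof of inequality \eqref{key2}}

All indices $j,j'$ in this section are congruent to $\nu$ modulo $4N$. We may take $f$ with spectrum in a compact subset of $\mathbb{R}^2\setminus\{0\}$, so that the sums are finite.

The two operators in \eqref{eq3.5} are uniformly bounded on $L^8$. By interpolation, their norms on $L^4$ are $O(2^{-N/6})$. Since $M2^{-N/6}\lesssim1$, we may insert the projections $G_k$ in both \eqref{key1} and \eqref{key2}. Put
$$g_{k,j}=c_kG_k\mathcal{A}_{\theta_k,j}W_jf,\qquad F_j=\sum_kg_{k,j},$$
and
$$U=\Big\|\Big(\sum_j|F_j|^2\Big)^{\frac12}\Big\|_4,\qquad V=\Big\|\Big(\sum_{j}\sum_k|g_{k,j}|^2\Big)^{\frac12}\Big\|_4 .$$
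By \eqref{eq3.2}, it suffices to prove that $U\lesssim M^{1/4+\varepsilon}\|f\|_4$.

Let $j'<j$, so that $j'\le j-4N$. The spectrum of $|F_j|^2$ lies in $\{|\xi|\le2^{2N+2-j}\}$. For $k\ne l$, \eqref{eq3.4} shows that the spectrum of $g_{k,j'}\overline{g_{l,j'}}$ lies in $\{|\xi|\ge\delta2^{5N-j-1}\}$. These two sets are disjoint, and so
$$\int|F_j|^2|F_{j'}|^2=\int|F_j|^2\sum_k|g_{k,j'}|^2 .$$
Expanding $U^4$ and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq5.1}
U^4\le\sum_j\|F_j\|_4^4+2U^2V^2 .
\end{equation}
After a dilation, \eqref{key1} gives $\|F_j\|_4\lesssim M^{1/4+\varepsilon}\|\widetilde W_jf\|_4$. Hence, by \eqref{eq3.2},
\begin{equation}\label{eq5.2}
\sum_j\|F_j\|_4^4\lesssim M^{1+4\varepsilon}\|f\|_4^4 .
\end{equation}

For $V$, we use the Cauchy--Schwarz inequality in $k$, followed by \eqref{eq3.2} and \eqref{eq3.3}:
$$V^4\le M\sum_k\Big\|\Big(\sum_j|g_{k,j}|^2\Big)^{\frac12}\Big\|_4^4\lesssim M\sum_k\|D_{\theta_k}G_kf\|_4^4\lesssim M\sum_k\|G_kf\|_4^4 .$$
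The map $f\mapsto(G_kf)_k$ has norm $O(1)$ from $L^2$ to $\ell^2(L^2)$, and from $L^q$ to $\ell^\infty(L^q)$ for every finite $q>4$. By interpolation, it has norm $O(1)$ from $L^4$ to $\ell^s(L^4)$ for every $s>4$. Taking $s$ close to $4$ and using H\"older's inequality in $k$, we obtain $V^4\lesssim M^{1+4\varepsilon}\|f\|_4^4$. Combined with \eqref{eq5.1} and \eqref{eq5.2}, this proves \eqref{key2}.\qed

\section{Proof of Theorem \ref{thm1.3}}

The norms of $T_\Omega$ on $L^p$ and $L^{p'}$ are equal, so we take $p>p_\beta$. Then $\gamma(p)<1/\beta$. For even $\Omega$ with integral zero, the multiplier of $T_\Omega$ is
$$m_\Omega(\xi)=\int_{S^1}\Omega(\theta)\log\frac1{|\theta\cdot\xi'|}d\theta .$$
The even functions with integral zero and $[\Omega]_\beta<\infty$ form a Banach space, on which $\|T_\Omega\|_2\le[\Omega]_\beta$. If the theorem were false, the closed graph theorem would give $\|T_\Omega\|_p\lesssim[\Omega]_\beta$ on this space. We will contradict that bound.

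Let $M$ be large and $N=\lceil M^{1/\beta}\rceil$. Take $v_1,\dots,v_M\in\mathbb{Z}^2$ in the first quadrant, with $|v_k|\le2M$ and with mutual angles $\gtrsim1/M$. Let $\theta_k$ be a unit vector orthogonal to $v_k$. Denote by $\omega_{k,t}$ the probability density which is uniform on the two arcs of length $t$ centered at $\pm\theta_k$. For signs $c_k=\pm1$, put
$$\Omega=\frac1M\sum_kc_k\big(\omega_{k,2^{-2N}}-\omega_{k,2^{-N}}\big).$$
This function is bounded and even, and has integral zero. For each unit vector $\xi$ and each $n\ge1$, only $O(n)$ indices satisfy $|\theta_k\cdot\xi|\le n/M$. Hence
$$[\Omega]_\beta\lesssim\frac1M\Big(N^\beta+\sum_{n\le M}\log^\beta\frac{{\rm e}M}n\Big)\lesssim1 .$$

Let $\xi\in\mathbb{Z}^2$ with $0<|\xi|\le M^2$. For each $k$, either $\xi\in\mathbb{R}v_k$ or $|\theta_k\cdot\xi'|\gtrsim M^{-3}$. It follows that
$$m_\Omega(\xi)=\frac{N\log2}M\sum_kc_k\chi_{\mathbb{R}v_k}(\xi)+O(M^32^{-N}).$$
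On the torus $\mathbb{T}^2$ with normalized measure, let $\Pi_k$ be the projection onto the frequencies in $\mathbb{R}v_k$. The multiplier $m_\Omega$ is continuous away from the origin, so de Leeuw's transference theorem \cite{del} applies. There are only $O(M^4)$ frequencies under consideration, and thus the error term has operator norm $O(M^72^{-N})=O(1)$. Consequently, for $q\in\{p,p'\}$ and every nonzero trigonometric polynomial $P$ with frequencies in $\{0<|\xi|\le M^2\}$,
\begin{equation}\label{eq6.1}
1+\|T_\Omega\|_p\gtrsim\frac NM\cdot\frac{\|\sum_kc_k\Pi_kP\|_q}{\|P\|_q}.
\end{equation}

First take $v_k=(M,k)$ and $P=\sum_kc_k{\rm e}^{iv_k\cdot x}$. By Khintchine's inequality, we can choose the signs so that $\|P\|_p\lesssim M^{1/2}$. The numerator in \eqref{eq6.1}, with $q=p$, is $\|\sum_k{\rm e}^{ikx_2}\|_p\gtrsim M^{1-1/p}$. So
\begin{equation}\label{eq6.2}
1+\|T_\Omega\|_p\gtrsim NM^{-1/2-1/p}.
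\end{equation}

Next, for large $H$, let the $v_k$ be the primitive lattice vectors in the first quadrant with $H/2\le|v_k|\le H$. Their number is $M\approx H^2$, and their mutual angles are at least $H^{-2}$. Take
$$P(x)=\sum_{\xi\in\mathbb{Z}^2\setminus\{0\}}\eta\Big(\frac\xi{MH}\Big){\rm e}^{i\xi\cdot x}.$$
Poisson summation gives $\|P\|_{p'}\lesssim(MH)^{2/p}\approx M^{3/p}$.

Each $u_k=\Pi_kP$ is a function of $v_k\cdot x$, with $\|u_k\|_2^2\approx M$ and $\|u_k\|_\infty\lesssim M$. For $k\ne l$, the map $x\mapsto(v_k\cdot x,v_l\cdot x)$ preserves the measure of $\mathbb{T}^2$. So $u_k$ and $u_l$ are independent. Therefore $Q=\sum_k|u_k|^2$ satisfies $\int Q\approx M^2$ and $\int Q^2\lesssim M^4$. By H\"older's inequality,
$$\int Q^{1/2}\ge\Big(\int Q\Big)^{3/2}\Big(\int Q^2\Big)^{-1/2}\gtrsim M .$$
Khintchine's inequality provides signs with $\|\sum_kc_ku_k\|_{p'}\ge\|\sum_kc_ku_k\|_1\gtrsim M$. Now \eqref{eq6.1}, with $q=p'$, gives
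\begin{equation}\label{eq6.3}
1+\|T_\Omega\|_p\gtrsim NM^{-3/p}.
\end{equation}

One of the lower bounds \eqref{eq6.2} and \eqref{eq6.3} is comparable to $M^{1/\beta-\gamma(p)}$, which tends to infinity with $M$. Since $[\Omega]_\beta\lesssim1$, this is the desired contradiction.\qed

\begin{thebibliography}{99}

\bibitem{adhpr} N. Accomazzo, F. Di Plinio, P. Hagelstein, I. Parissis and L. Roncal, Directional square functions, Anal. PDE \textbf{16} (2023), 1651--1699.

\bibitem{cz} A. P. Calder\'on and A. Zygmund, On singular integrals, Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{cd} Y. Chen and Y. Ding, $L^p$ bounds for the commutators of singular integrals and maximal singular integrals with rough kernels, Trans. Amer. Math. Soc. \textbf{367} (2015), 1585--1608.

\bibitem{crw} R. R. Coifman, R. Rochberg and G. Weiss, Factorization theorems for Hardy spaces in several variables, Ann. of Math. \textbf{103} (1976), 611--635.

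\bibitem{cor} A. C\'ordoba, Geometric Fourier analysis, Ann. Inst. Fourier \textbf{32} (1982), 215--226.

\bibitem{del} K. de Leeuw, On $L_p$ multipliers, Ann. of Math. \textbf{81} (1965), 364--379.

\bibitem{dl} Y. Ding and X. Lai, Weak type $(1,1)$ bound criterion for singular integrals with rough kernel and its applications, Trans. Amer. Math. Soc. \textbf{371} (2019), 1649--1675.

\bibitem{drf} J. Duoandikoetxea and J. L. Rubio de Francia, Maximal and singular integral operators via Fourier transform estimates, Invent. Math. \textbf{84} (1986), 541--561.

\bibitem{fgp} D. Fan, K. Guo and Y. Pan, A note of a rough singular integral operator, Math. Inequal. Appl. \textbf{2} (1999), 73--81.

\bibitem{gra} L. Grafakos, Classical Fourier Analysis, third edition, Graduate Texts in Mathematics \textbf{249}, Springer, New York, 2014.

\bibitem{ghr} L. Grafakos, P. Honz\'ik and D. Ryabogin, On the $p$-independence boundedness property of Calder\'on--Zygmund theory, J. Reine Angew. Math. \textbf{602} (2007), 227--234.

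\bibitem{gs} L. Grafakos and A. Stefanov, $L^p$ bounds for singular integrals and maximal singular integrals with rough kernels, Indiana Univ. Math. J. \textbf{47} (1998), 455--469.

\bibitem{gsw} L. Guth, N. Solomon and H. Wang, Incidence estimates for well spaced tubes, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{hon} P. Honz\'ik, On $p$ dependent boundedness of singular integral operators, Math. Z. \textbf{267} (2011), 931--937.

\bibitem{hsw} G. Hu, Q. Sun and X. Wang, $L^p(\mathbb{R}^n)$ bounds for commutators of convolution operators, Colloq. Math. \textbf{93} (2002), 11--20.

\bibitem{ht} G. Hu and X. Tao, An endpoint estimate for the commutators of singular integral operators with rough kernels, arXiv preprint, 2020.

\bibitem{hrt} T. Hyt\"onen, L. Roncal and O. Tapiola, Quantitative weighted estimates for rough homogeneous singular integrals, Israel J. Math. \textbf{218} (2017), 133--164.

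\bibitem{lx} S. Lin and Q. Xue, Weak endpoint estimate for commutators of rough maximal singular integral operators, arXiv:2609.34311.

\bibitem{se} A. Seeger, Singular integral operators with rough convolution kernels, J. Amer. Math. Soc. \textbf{9} (1996), 95--105.

\bibitem{sw} E. M. Stein and G. Weiss, Interpolation of operators with change of measures, Trans. Amer. Math. Soc. \textbf{87} (1958), 159--172.

\bibitem{st} E. Szemer\'edi and W. T. Trotter, Extremal problems in discrete geometry, Combinatorica \textbf{3} (1983), 381--392.

\end{thebibliography}

\end{document}
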